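\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{que}[thm]{Question}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\HH}{\mathbf H}
\newcommand{\II}{\mathbf I}
\newcommand{\fg}{\mathfrak g}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cR}{\mathcal R}
\newcommand{\cW}{\mathcal W}
\newcommand{\vb}{\mathbf b}
\newcommand{\vp}{\mathbf p}
\newcommand{\vq}{\mathbf q}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Cov}{Cov}

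\begin{document}

\title{Zero--one laws for Dirichlet's theorem on manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\psi$ be any non-increasing function. We prove that almost every or almost no point of a smooth nondegenerate manifold is $\psi$-Dirichlet, according to the convergence or divergence of an explicit series. The same law holds on the whole space of $m\times n$ matrices, which answers a question of Kleinbock and Wadleigh with no further assumption on $\psi$. We also extend their inhomogeneous law to manifolds, for every fixed non-integer shift. The proofs rest on equidistribution with an exponential rate in the space of lattices, which we obtain by an entropy argument.
\end{abstract}

\maketitle

\section{Introduction and motivation}

\subsection{Improving Dirichlet's theorem}
Fix $m,n\ge1$, put $d=m+n$, and let $M_{m,n}$ be the space of real $m\times n$ matrices. Given a non-increasing $\psi:[T_0,\infty)\to(0,\infty)$, a matrix $A\in M_{m,n}$ is called \emph{$\psi$-Dirichlet} if the system
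\begin{equation}\label{dir}
\|A\vq-\vp\|^m<\psi(T),\qquad \|\vq\|^n<T
\end{equation}
has a nonzero integer solution for every large $T$. The norms here are supremum norms. By Dirichlet's theorem, every matrix qualifies when $\psi(T)>1/T$. Almost no matrix qualifies when $\psi(T)=c/T$ with $c<1$ \cite{DS,KWe}. Kleinbock and Wadleigh \cite[Question 1.4]{KW19} asked where the transition takes place.

\begin{que}\label{q1}
For which non-increasing $\psi$ is almost every matrix $\psi$-Dirichlet, and for which is almost none?
\end{que}

They settled the case $m=n=1$ in \cite{KW18}, assuming that $T\psi(T)$ is non-decreasing. For general $m,n$ the relevant series was found by Kleinbock, Str\"ombergsson and Yu \cite{KSY}. Put
\[
F(T)=1-T\psi(T),\qquad \varkappa=\frac{d^2+d-4}2,\qquad
\Upsilon(x)=\begin{cases}x^{\varkappa}\log^{d(d-1)/2}(1+1/x),&x>0,\\0,&x\le0.\end{cases}
\]
The series is
\begin{equation}\label{series}
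\sum_k\frac{\Upsilon(F(k))}{k}.
\end{equation}
For positive non-increasing $F$, the paper \cite{KSY} proves the convergence half of a zero--one law, and the divergence half under an additional hypothesis. Str\"ombergsson and Yu \cite{SY} removed that hypothesis. They require only that $F$ be positive and that $F(T')\ll F(T)$ for $T\le T'\le2T$. They leave open whether this regularity condition can be substantially weakened.

\subsection{Approximation on manifolds: the main results}
The problem is much harder when the entries of $A$ depend on each other. This version goes back to Davenport and Schmidt \cite{DS}, who studied the points $(x,x^2)$. Kleinbock and Weiss \cite{KWe} showed that almost no point of a nondegenerate manifold is $(c/T)$-Dirichlet if $c$ is small. Shah \cite{Sh} reached every $c<1$ for analytic curves, and Shah and Yang \cite{ShY} did so for smooth manifolds. These last two results use Ratner's theorems and give no information once $T\psi(T)\to1$. For asymptotic approximation, by contrast, Khintchine's theorem is known on all nondegenerate manifolds \cite{BY,BD}.

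\begin{que}\label{q2}
Does the series \eqref{series} also govern $\psi$-Dirichlet points on nondegenerate manifolds?
\end{que}

We answer both questions at once. A $C^\infty$ map from an open subset of a Euclidean space to $\R^n$ is \emph{nondegenerate} if, at almost every point, its partial derivatives of positive order span $\R^n$. Call
\[
\Phi:U=U_1\times\dots\times U_m\to M_{m,n}
\]
\emph{admissible} if the $i$th row of $\Phi(s_1,\dots,s_m)$ is $\phi_i(s_i)$, where each $\phi_i:U_i\to\R^n$ is nondegenerate. Transposes of such maps are also called admissible. The examples include all nondegenerate manifolds, viewed as rows (linear forms) or as columns (simultaneous approximation). They also include the identity map of $M_{m,n}$.

\begin{thm}\label{main}
Let $\Phi:U\to M_{m,n}$ be admissible and let $\psi$ be non-increasing. The set of $s\in U$ for which $\Phi(s)$ is $\psi$-Dirichlet has full Lebesgue measure if \eqref{series} converges, and measure zero if \eqref{series} diverges.
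\end{thm}

For example, let $\psi(T)=(1-(\log T)^{-\tau})/T$ with $\tau>0$. Then the point $(x,x^2,\dots,x^n)$ is $\psi$-Dirichlet
\begin{itemize}
\item for almost every $x$ if $\tau>2/(n^2+3n-2)$;
\item for almost no $x$ if $\tau\le2/(n^2+3n-2)$.
\end{itemize}

For the inhomogeneous problem, a pair $(A,\vb)\in M_{m,n}\times\R^m$ is called $\psi$-Dirichlet if the inequalities $\|A\vq+\vb-\vp\|^m<\psi(T)$, $\|\vq\|^n<T$ have an integer solution for every large $T$. The main theorem of \cite{KW19} is a zero--one law for such pairs. Kim and Kim \cite{KK} proved it for fixed $\vb\notin\Z^m$. It too holds on manifolds.

\begin{thm}\label{inhom}
Let $\Phi$ be admissible, $\psi$ non-increasing and $\vb\in\R^m\smallsetminus\Z^m$. The set of $s\in U$ for which $(\Phi(s),\vb)$ is $\psi$-Dirichlet has full measure if $\sum_k 1/(k^2\psi(k))$ converges, and measure zero otherwise.
\end{thm}

In \S2 we reduce Theorem \ref{main} to an equidistribution statement, Theorem \ref{equi}. That such a statement would give the convergence half was pointed out in \cite{KSY}. In \S3 we reduce Theorem \ref{equi} to a statement about one unipotent flow, Theorem \ref{unip}. Theorem \ref{inhom} is deduced in \S4, and Theorem \ref{unip} is proved in \S5. The last section treats self-similar measures and lists some open questions.

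\section{Shrinking targets and the homogeneous law}

Let $G=\SL_d(\R)$, with Lie algebra $\fg$, and let $\Gamma=\SL_d(\Z)$. Let $\mu$ be the invariant probability measure on the space $X=G/\Gamma$ of unimodular lattices. Write $\lambda_1(\Lambda)$ for the least supremum norm of a nonzero vector of $\Lambda$, and put
\[
g_t=\diag(e^{t/m}I_m,e^{-t/n}I_n),\qquad u(A)=\begin{pmatrix}I_m&A\\0&I_n\end{pmatrix},\qquad\Lambda_A=u(A)\Z^d.
\]
Then $g_tu(A)g_{-t}=u(e^{\omega t}A)$, where $\omega=\frac1m+\frac1n$.

For a smooth real function $f$ on $X$, let $\|f\|_\ell$ and $\|f\|_{2,\ell}$ be the largest supremum norm and the largest $L^2$ norm of its derivatives of order at most $\ell$ along a fixed basis of $\fg$. By exponential mixing \cite[\S3]{KM99} we can fix $\ell\ge1$ and $\gamma_0>0$ such that
\begin{equation}\label{mix}
\big|\mu\big(f_1\cdot(f_2\circ g)\big)-\mu(f_1)\mu(f_2)\big|\ll\|g\|^{-\gamma_0}\|f_1\|_{2,\ell}\|f_2\|_{2,\ell}\qquad(g\in G).
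\end{equation}
By \emph{smoothing} a set $S\subset X$ at scale $\eps$ we mean convolving its indicator with a bump function on the $\eps$-ball of $G$. The resulting $f:X\to[0,1]$ satisfies $\mu(f)=\mu(S)$, $\|f\|_\ell\ll\eps^{-\ell}$ and $\|f\|_{2,\ell}\ll\eps^{-\ell}\mu(S)^{1/2}$.

We say that a probability measure $\sigma$ on $M_{m,n}$ has property \eqref{EE} if there is $\delta>0$ such that, for all $0\le t_1\le t_2$ and all $f_1,f_2$,
\begin{equation}\label{EE}\tag{E}
\int f_1(g_{t_1}\Lambda_A)\big(f_2(g_{t_2}\Lambda_A)-\mu(f_2)\big)\,d\sigma(A)=O\big(e^{-\delta(t_2-t_1)}\|f_1\|_\ell\|f_2\|_\ell\big).
\end{equation}
The case $f_1=1$, $t_1=0$ is equidistribution at a single time.

Let $\Phi$ be admissible. Call a closed cube $B\subset U$ \emph{regular} if the following conditions hold throughout $B$. First, for some fixed $l$, the derivatives of each $\phi_i$ of orders $1,\dots,l$ span its target space. Second, after renumbering the coordinates, the first partial derivative $\partial_1\Phi$ does not vanish. It then has rank one. For $d=2$ we reflect the first coordinate if necessary, so that $\partial_1\Phi>0$. At a density point of the set where the differential of $\phi_i$ vanishes, all its higher derivatives vanish too. Hence countably many regular cubes cover almost all of $U$.

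\begin{thm}\label{equi}
The image under an admissible map of normalized Lebesgue measure on a regular cube has property \eqref{EE}.
\end{thm}

For Lebesgue measure on $M_{m,n}$ such estimates are known; see \cite[\S3]{SY} and the references there. For planar curves, equidistribution with an exponential rate is due to L.~Yang \cite{Y}. We know of no published source for the general case, so we give a full proof. Theorem \ref{main} follows from Theorem \ref{equi} and the next proposition.

\begin{prop}\label{law}
Let $\sigma$ have property \eqref{EE} and let $\psi$ be non-increasing. The $\psi$-Dirichlet matrices have $\sigma$-measure one if \eqref{series} converges, and zero otherwise.
\end{prop}

\subsection{The correspondence}
Solvability of \eqref{dir} at $\lceil T\rceil$ implies solvability at $T$. So only the values of $\psi$ at integers matter, and we may assume that $\psi$ is continuous. As in \cite{KM99,KW19}, define a new variable $t$ and a function $r$ by
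\[
t=\tfrac md\log T-\tfrac nd\log\psi(T),\qquad r(t)=-\tfrac1d\log\big(T\psi(T)\big).
\]
Both $t-nr(t)=\log T$ and $t+mr(t)=-\log\psi(T)$ are non-decreasing in $t$, so $r$ is $1$-Lipschitz. Put $\Delta=-\log\lambda_1$ and $\cK_r=\{\Delta\le r\}$. The function $t\mapsto\Delta(g_t\Lambda)$ is $1$-Lipschitz as well. The system \eqref{dir} has no nonzero solution exactly when $g_t\Lambda_A\in\cK_{r(t)}$. By \cite[Theorem 1.3]{KSY},
\begin{equation}\label{ksy}
\mu(\cK_r)\asymp r\Upsilon(r)\qquad(r\to0^+).
\end{equation}
Note that $\Upsilon$ is non-decreasing and that $\Upsilon(2x)\le2^\varkappa\Upsilon(x)$. Fix a small $r_0>0$ and put $\rho(t)=\min(r_+(t),r_0)$, where $r_+=\max(r,0)$.

\begin{lem}\label{sumint}
The series \eqref{series} converges if and only if $\int^\infty\Upsilon(\rho(t))\,dt<\infty$.
\end{lem}

\begin{proof}
For $k\le T\le k+1$, the monotonicity of $\psi$ gives $F_+(k)-1/k\le F_+(T)\le F_+(k+1)+1/k$. Since $\sum\Upsilon(1/k)/k<\infty$, the series converges if and only if $\int\Upsilon(F(T))\,dT/T$ does.

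Suppose that $r$ is unbounded above. Then this integral diverges, because $T\psi(T)\le1/4$ implies $F\ge1/2$ on $[T,2T]$. The integral in the lemma also diverges, because $r$ is Lipschitz.

Suppose that $r$ is bounded above. We have $F_+(T)\asymp\rho(t)$ and $dT/T=dt-n\,dr(t)$. Up to an additive constant, $\int^t\Upsilon(\rho)\,dr$ equals $\int_0^{r(t)}\Upsilon(\min(x,r_0))\,dx$, which is bounded. The lemma follows.
\end{proof}

\subsection{Smaller targets}
The idea of passing to targets which admit no quick return is taken from \cite{SY}. Our construction is a variant of those in \cite{KSY,SY}.

\begin{lem}\label{targets}
For small $r>0$ there is a smooth $f_r:X\to[0,1]$ with $\mu(f_r)\asymp r\Upsilon(r)$ and $\|f_r\|_\ell\ll r^{-\ell}$, such that $f_r(\Lambda)\ne0$ implies
\[
\Delta(\Lambda)\le r\qquad\text{and}\qquad\Delta(g_\tau\Lambda)\ge|\tau|/d-r\quad\text{for }|\tau|\le\tfrac1{10}\log(1/r).
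\]
\end{lem}

\begin{proof}
Fix $\frac13<\alpha_1<\beta_1<\dots<\alpha_{d-1}<\beta_{d-1}<\frac12$ and a small $c>0$. Consider the $h\in G$ with
\[
r^{\beta_i}\le h_{ij}\le r^{\alpha_i},\quad -2cr\le h_{ij}h_{ji}\le-cr\quad(i<j),\qquad|h_{ii}-1|\le cr\quad(i<d).
\]
Near the identity, the entries other than $h_{dd}$ are coordinates on $G$. So the lattices $h\Z^d$ form a set of measure $\asymp r^{d-1}(r\log\frac1r)^{d(d-1)/2}\asymp r\Upsilon(r)$. A product of three off-diagonal entries is $o(r)$. Hence $\det h=1$ puts every diagonal entry within $r/4$ of $1$, provided $c$ is small.

We claim that $\|hv\|\ge1-r/4$ for all nonzero $v\in\Z^d$. This is clear if $\|v\|\ge2$ or $v=\pm e_i$. Otherwise let $i<j$ be the last two indices in the support of $v$. The choice of exponents gives
\[
v_i(hv)_i=h_{ii}+v_iv_jh_{ij}(1+o(1)),\qquad v_j(hv)_j=h_{jj}+v_iv_jh_{ji}(1+o(1)).
\]
The claim follows because $h_{ij}$ and $h_{ji}$ have opposite signs.

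Let $f_r$ be the smoothing of our set at a small multiple of $r$. If $f_r(\Lambda)\ne0$, then $\Delta(\Lambda)\le r$, and $\Lambda=h\Z^d$ with $|h_{ii}-1|\le r$ and $|h_{ij}|\le r^{1/3}$ for $i\ne j$. In the stated range of $\tau$ we then have $\|g_\tau he_d\|\le e^{r-\tau/n}$ if $\tau\ge0$, and $\|g_\tau he_1\|\le e^{r+\tau/m}$ if $\tau\le0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{law}]
\emph{Convergence.} By Lemma \ref{sumint} and the Lipschitz property, $r_+(t)\to0$. For large $t$ the function $\tilde r(t)=\max(r(t),t^{-2})$ is $1$-Lipschitz, and $\int^\infty\Upsilon(\tilde r)<\infty$. If $g_t\Lambda_A\in\cK_{r(t)}$ and $|t'-t|\le\tilde r(t)/2$, then $\tilde r(t')\asymp\tilde r(t)$ and $g_{t'}\Lambda_A\in\cK_{3\tilde r(t')}$. Hence the integral
\[
\int^\infty \mathbf 1_{\cK_{3\tilde r(t)}}(g_t\Lambda_A)\,\frac{dt}{\tilde r(t)}
\]
is infinite whenever $A$ is not $\psi$-Dirichlet. By smoothing, \eqref{EE} and \eqref{ksy}, its $\sigma$-mean is $\ll\int^\infty(\Upsilon(\tilde r(t))+e^{-\delta t}t^{2\ell+2})\,dt<\infty$.

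\emph{Divergence.} Put $p_k=\int_k^{k+1}\Upsilon(\rho(t))\,dt$, and keep only the large integers $k$ with $p_k\ge k^{-2}$. The sum of these $p_k$ still diverges. Put $L_k=\log(1/p_k)$ and $I_k=\{t\in[k,k+1):\rho(t)\ge p_k^3\}$. Let $\rho'(t)$ be the largest power of $2$ not exceeding $\rho(t)/(4d)$. Define
\[
F_k(\Lambda)=\int_{I_k}f_{\rho'(t)}(g_{t-k}\Lambda)\frac{dt}{\rho(t)},\qquad Y_k(A)=F_k(g_k\Lambda_A).
\]
Since $r_0$ is small, $\Upsilon(p_k^3)\le p_k/2$, and so $\mu(F_k)\asymp p_k$. Also $\|F_k\|_\ell\ll p_k^{-C}$ for a constant $C$. Thus \eqref{EE} gives, with respect to $\sigma$,
\begin{equation}\label{cov}
\E Y_k\asymp p_k,\qquad|\Cov(Y_k,Y_j)|\ll e^{-\delta|j-k|}(p_kp_j)^{-C}.
\end{equation}

Fix $A$, and call $t\in\bigcup I_k$ a \emph{hit} if $f_{\rho'(t)}(g_t\Lambda_A)\neq0$. Let $t,t'$ be hits with $|t-t'|\le\frac1{10}\log(1/\rho(t))$. Lemma \ref{targets} gives $|t-t'|\le(\rho(t)+\rho(t'))/4$. As $\rho$ is $1$-Lipschitz, it follows that $|t-t'|\le\frac23\rho(t)$ and $\rho(t')\ge\frac13\rho(t)$. So the integral of $1/\rho(t')$ over all such $t'$ is at most $4$. For $t\in[k,k+1]$ the Lipschitz property also gives $p_k\gg\rho(t)\Upsilon(\rho(t))$, whence $\log(1/\rho(t))\gg L_k$. Therefore, for each fixed $C'$,
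\begin{equation}\label{cluster}
\sum_{j:\ |j-k|\le2C'L_k,\ p_j\le p_k}Y_j\ll1 .
\end{equation}
In particular $Y_k\ll1$.

Take $C'=2(2C+1)/\delta$. Fix $k$ and consider the $j$ with $p_j\le p_k$.
\begin{itemize}
\item If $|j-k|\ge C'L_j$, then $\Cov(Y_k,Y_j)\ll p_ke^{-\delta|j-k|/2}$ by \eqref{cov}.
\item If $|j-k|<C'L_j$ and $p_j\le p_k^2$, then $\E Y_kY_j\ll p_j\le p_ke^{-|j-k|/(2C')}$.
\item All other $j$ occur in \eqref{cluster}, so the sum of their $\E Y_kY_j$ is $O(p_k)$.
\end{itemize}
Hence the variance of $\sum_{k\le N}Y_k$ is $O(\sum_{k\le N}p_k)$. By Chebyshev's inequality $\sum Y_k=\infty$ almost surely. So there are arbitrarily large hits, and each hit $t$ satisfies $g_t\Lambda_A\in\cK_{r(t)}$.
\end{proof}

\section{Expansion, avoidance and equidistribution}

Fix a regular cube $B$ and write $x_t(s)=g_t\Lambda_{\Phi(s)}$. Representations are real and finite-dimensional, and carry Euclidean norms. Lebesgue measure is denoted by $|\cdot|$, and the matrix units by $E_{ij}$.

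We use two facts about polynomials of bounded degree on a cube $Q$. The first is the Remez inequality
\begin{equation}\label{remez}
\big|\{s\in Q:\|P(s)\|<\eps\sup\nolimits_Q\|P\|\}\big|\ll\eps^{\alpha}|Q|.
\end{equation}
Here $\alpha>0$ depends only on the degree and the dimension, and $\alpha=1/\deg P$ in one variable. The second is quantitative nondivergence.

\begin{thm}[{\cite[Theorem 5.2]{KM98}}]\label{km}
Let $h$ be a polynomial map into $\mathrm{GL}_k(\R)$. Suppose that $\sup_Q\|h(s)\mathbf v\|\ge c_0>0$ for all $j\ge1$ and all nonzero decomposable $\mathbf v\in\bigwedge^j\Z^k$. Then
\[
|\{s\in Q:\lambda_1(h(s)\Z^k)<\eps\}|\ll\eps^\alpha|Q|,
\]
where $\alpha>0$ and the implied constant depend only on $c_0$, the degree and the dimensions.
\end{thm}

\subsection{Expansion}
The next lemma is a quantitative form of the linear expansion which underlies \cite{Sh}.

\begin{lem}\label{expand}
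Let $V$ be a representation of $G$ without nonzero fixed vectors. There are $C,\beta>0$ such that every cube $Q\subset B$ of sufficiently small side $\rho$ satisfies
\[
\sup_{s\in Q}\|g_tu(\Phi(s))v\|\gg\rho^Ce^{\beta t}\|v\|\qquad(t\ge0,\ v\in V).
\]
\end{lem}

\begin{proof}
Inverse transposition, followed by a swap of the two blocks, turns the column case into the row case. So we treat the latter. Choose the norm so that $\SO(d)$ acts isometrically and symmetric matrices act by self-adjoint operators. The constant $C$ may grow from line to line.

\emph{Step 1: $m=1$.} Let $H=E_{11}-I/(n+1)$, and let $\pi_+$ be the orthogonal projection onto the sum of the positive eigenspaces of $H$ in $V$. Let the unit row vectors $x_0,\dots,x_{n+1}\in\R^{n+1}$ be the vertices of a regular simplex. Choose $k_j\in\SO(n+1)$ with first row $x_j$. We claim that
\begin{equation}\label{simplex}
\max_j\|\pi_+k_jv\|\gg\|v\|.
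\end{equation}
Suppose that all $\pi_+k_jv$ vanish. The matrices $J_j=k_j^{-1}Hk_j=x_j^{\top}x_j-I/(n+1)$ satisfy $\langle J_jv,v\rangle\le0$, with equality only if $J_jv=0$. Since $\sum J_j=0$, every $J_j$ kills $v$. The commutators $[J_i,J_j]$, $i\ne j$, are nonzero multiples of $x_i^\top x_j-x_j^\top x_i$, so they span $\mathfrak{so}_{n+1}$. This algebra acts irreducibly on traceless symmetric matrices. Hence the $J_j$ generate $\fg$, and $v=0$. This proves \eqref{simplex}.

Let $L$ be a unit linear form on $\R^{n+1}$. The Taylor polynomial of degree $l$ of $L(1,\Phi(s))$ at the center of $Q$ has a coefficient of size $\gg1$. So its supremum on $Q$ is $\gg\rho^l$, while the remainder is $O(\rho^{l+1})$. By \eqref{remez}, $|L(1,\Phi(s))|\gg\rho^l$ outside a subset of $Q$ of measure less than $|Q|/(n+1)$. We can therefore choose $\xi_0,\dots,\xi_{n+1}\in\Phi(Q)$ one after another, so that any $n+1$ of the rows $(1,\xi_j)$ have determinant $\gg\rho^C$ in absolute value.

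Write $(1,\xi_{n+1})=\sum_{j\le n}c_j(1,\xi_j)$, and define a matrix $h$ by $x_jh=c_j(1,\xi_j)$ for $j\le n$. Rescale $h$, and interchange $x_0$ and $x_1$ if necessary, so that $h\in G$. Then $\|h\|\ll\rho^{-C}$, and $x_jh$ is proportional to $(1,\xi_j)$ for all $j\le n+1$. So $k_jh=p_ju(\xi_j)$, where $\|p_j\|\ll\rho^{-C}$ and the first row of $p_j$ is proportional to $e_1^\top$. Such a $p_j$ preserves $\ker\pi_+$. Applying \eqref{simplex} to $hv$ gives $\max_j\|\pi_+u(\xi_j)v\|\gg\rho^C\|v\|$. This proves the lemma for $m=1$.

\emph{Step 2: general $m$.} Replacing $v$ by $u(A_0)v$ and $\Phi$ by $\Phi-A_0$, we may assume that $0\in\Phi(Q)$. Let $S_i\ni0$ be the set of $i$th rows of elements of $\Phi(Q)$. Let $G_i\cong\SL_{n+1}(\R)$ act on the coordinates $i,m+1,\dots,d$, and let $H_i$ and $u_i$ be its copies of $H$ and $u$. Write $v=v^0+v'$, where $v^0$ is the orthogonal projection of $v$ to the $G_i$-fixed vectors. We claim that for $\tau,\tau'\ge0$,
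\begin{equation}\label{onerow}
\sup_{\xi\in S_i}\|e^{\tau H_i}u_i(e^{\tau'}\xi)v\|\gg\|v^0\|+\rho^Ce^{\beta\tau}\|v'\|.
\end{equation}
Put $\tilde v=e^{-\tau'H_i}v'$. The supremum for $v'$ in place of $v$ equals $M=\sup_\xi\|e^{(\tau+\tau')H_i}u_i(\xi)\tilde v\|$. Step 1 gives $\|\tilde v\|\ll\rho^{-C}e^{-\beta(\tau+\tau')}M$, and the choice $\xi=0$ gives $\|e^{(\tau+\tau')H_i}\tilde v\|\le M$. Since $x\mapsto\log\|e^{xH_i}\tilde v\|$ is convex, we get $\|v'\|\ll\rho^{-C}e^{-\beta\tau}M$. This proves \eqref{onerow}.

The $G_i$ generate $G$, so $\|v'\|\gg\|v\|$ for some $i$, say $i=1$. With $\tau=(n+1)t/(mn)$ we have $g_t=e^{\tau(H_1+\dots+H_m)}$. If $A$ has rows $A_1,\dots,A_m$, then
\[
g_tu(A)=b_m\cdots b_1,\qquad b_i=e^{\tau H_i}u_i\big(e^{(i-1)\tau/(n+1)}A_i\big).
\]
Choose $A_1,\dots,A_m$ in turn using \eqref{onerow}. The first factor multiplies the norm by $\gg\rho^Ce^{\beta\tau}$, and each later one by $\gg\rho^C$.
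\end{proof}

\subsection{Avoidance}
Let $W=\operatorname{End}(\fg)$, with the lattice $\operatorname{End}(\fg_\Z)$. Let $g\in G$ act on $W$ by left multiplication by $\Ad g$. Put
\[
V=\textstyle\bigwedge W\big/(\bigwedge W)^G,\qquad K=2\dim V,
\]
where $\bigwedge W$ is the full exterior algebra. We give $V$ the quotient norm. It has no nonzero fixed vectors. The fixed subspace $(\bigwedge W)^G$ is rational, so the integer points project to a $\Gamma$-invariant lattice $V_\Z$.

Call $h\Gamma\in X$ \emph{$R$-resonant} if there is a nonzero $v\in hV_\Z$ with
\[
\|v\|\le R\qquad\text{and}\qquad\|E_{12}v\|\le R^{-K},
\]
where $E_{12}$ acts as an element of $\fg$. The next proposition plays the role of the avoidance principle of \cite{LMMS}.

\begin{prop}\label{avoid}
There are $\eps_1,\eps_2,\alpha>0$ with the following property. Let $t$ be large, and let $Q\subset B$ be a \emph{$t$-cube}, meaning a cube with side between $e^{-\eps_1t}$ and $2e^{-\eps_1t}$. Let $c\in G$ and $R\ge1$ satisfy $\|c\|,R\le e^{\eps_2t}$. Then
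\[
\big|\{s\in Q:\ cx_t(s)\text{ is $R$-resonant, or }\lambda_1(cx_t(s))<1/R\}\big|\ll R^{-\alpha}|Q|.
\]
\end{prop}

\begin{proof}
Apply Lemma \ref{expand} to the quotients of $\bigwedge V$ and $\bigwedge\R^d$ by their fixed subspaces, and take $\eps_1=\beta/(2C)$. Let $\tilde\Phi$ be the Taylor polynomial of $\Phi$ at the center of $Q$, of a fixed degree so large that $e^{\omega t}\|\Phi-\tilde\Phi\|\ll e^{-2t}$ on $Q$. Put $h(s)=cg_tu(\tilde\Phi(s))$. If $\eps_2$ is small, then
\begin{equation}\label{poly}
h(s)=(I+O(e^{-t}))\,cg_tu(\Phi(s))\ \text{ on }Q,\qquad\sup_Q\|h(s)\mathbf v\|\ge e^{\beta t/4}\|\bar{\mathbf v}\|.
\end{equation}
Here $\mathbf v$ lies in $\bigwedge V$ or $\bigwedge\R^d$, and $\bar{\mathbf v}$ is its class modulo fixed vectors. If $\mathbf v$ is integral and not fixed, then $\|\bar{\mathbf v}\|\gg1$. Theorem \ref{km} now gives the assertion about $\lambda_1$.

For resonance, give $V$ the new Euclidean norm
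\[
\|v\|_*^2=R^{-4}\|v\|^2+R^{2K-2}\|E_{12}v\|^2.
\]
If $cx_t(s)$ is $R$-resonant and $\eps_2$ is small, then $h(s)V_\Z$ contains a nonzero vector with $\|v\|_*\le3/R$. So it suffices to check the hypothesis of Theorem \ref{km} for this norm.

Let $\mathbf v\in\bigwedge^jV_\Z$ be nonzero and decomposable. If it is not fixed, then \eqref{poly} gives $\sup_Q\|h(s)\mathbf v\|_*\gg R^{-2j}e^{\beta t/4}\ge1$. If it is fixed, it represents a nonzero $G$-invariant subspace of $V$. The operator $E_{12}$ is nonzero on every such subspace, because $\fg$ is simple and $V^G=0$. These subspaces form a compact family, so the norm of $E_{12}$ on them is $\gg1$. Hence $\|h(s)\mathbf v\|_*=\|\mathbf v\|_*\gg R^{K-1-2(j-1)}\ge1$.
\end{proof}

\subsection{Reduction to one unipotent flow}
Put
\[
w(\theta)=I+\theta E_{12},\qquad a=\diag(2,\tfrac12,1,\dots,1),\qquad P_Nf(y)=\int_0^1f(a^Nw(\theta)y)\,d\theta.
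\]
Thus $aw(\theta)a^{-1}=w(4\theta)$. Let $X(\delta,N)$ be the set of $x\in X$ which satisfy $\lambda_1(x)\ge2^{-\delta N}$ and are not $2^j$-resonant for any integer $j\in[\delta N,N]$.

\begin{thm}\label{unip}
There is $\delta>0$ such that the following holds for all large integers $N$. If $y\in X$, $\mu(f)=0$ and $\|f\|_\ell\le1$, then
\[
|P_Nf(y)|\le2^{-\delta N}+4\,\big|\{\theta\in[0,1]:a^jw(\theta)y\notin X(\delta,N)\text{ for some }j\in\{0,\dots,N\}\}\big|.
\]
\end{thm}

\begin{proof}[Proof of Theorem \ref{equi} assuming Theorem \ref{unip}]
We may assume that $\mu(f_2)=0$, that $\|f_i\|_\ell\le1$, and that $t_2-t_1$ is large. Put $t=t_2$ and $N=\lfloor\eps_3(t_2-t_1)\rfloor$, where $\eps_3>0$ is a small constant. Tile $B$ by $t$-cubes $Q$ with centers $s_Q$.

The matrix $u(\partial_1\Phi(s_Q))-I$ is nilpotent of rank one. It therefore equals $c_QE_{12}c_Q^{-1}$, with $c_Q$ in a fixed compact subset of $G$. For $s\in Q$ and $0\le\theta\le e^{\omega t/2}$, Taylor's formula gives
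\begin{equation}\label{shift}
g_tu\big(\Phi(s+\theta e^{-\omega t}e_1)\big)=u\big(O(\theta e^{-\eps_1t}+\theta^2e^{-\omega t})\big)\,c_Qw(\theta)c_Q^{-1}\,g_tu(\Phi(s)).
\end{equation}
In the integral in \eqref{EE}, replace $s$ by $s+4^N\theta e^{-\omega t}e_1$ and average over $\theta\in[0,1]$. The boundary error and the change in the factor $f_1(x_{t_1}(s))$ are $O(4^Ne^{-\omega(t_2-t_1)})$. By \eqref{shift}, up to an error exponentially small in $t_2-t_1$, the integral is bounded in absolute value by
\[
\frac1{|B|}\sum_Q\int_Q\big|P_N(f_2\circ c_Q)\big(a^{-N}c_Q^{-1}x_t(s)\big)\big|\,ds.
\]
Apply Theorem \ref{unip}. Then, for fixed $\theta$ and $j$, apply Proposition \ref{avoid} with $c=a^jw(\theta)a^{-N}c_Q^{-1}$. The resulting bound is $O(2^{-\delta N}+N^22^{-\alpha\delta N})$.
\end{proof}

\section{The inhomogeneous law}

Let $\Lambda_{A,\vb}=u(A)(\Z^d+(\vb,0))$. This is a \emph{grid}, that is, a translate of a unimodular lattice. If $v$ is a vector of the dual lattice, then $\chi(v)=\langle v,x\rangle\bmod1$ is the same for all points $x$ of the grid. Write $|\chi(v)|$ for its distance to $0$. Following \cite{KK}, we detect large holes in a grid by short dual vectors with $|\chi(v)|$ bounded below.

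\begin{proof}[Proof of Theorem \ref{inhom}]
Take $\psi$ continuous and $r$ as in \S2.1. By \cite[\S3]{KW19}, the pair $(A,\vb)$ fails to be $\psi$-Dirichlet exactly when $g_t\Lambda_{A,\vb}$ misses the open ball of radius $e^{-r(t)}$ about $0$ for an unbounded set of $t$. Moreover, the series in the theorem converges exactly when $\sum_ke^{dr(k)}$ does.

Smoothing at a fixed scale gives a majorant $f^\eps$ of the indicator of $\{\lambda_1(\Lambda^*)\le\eps\}$. By Siegel's mean value formula it satisfies
\[
\mu(f^\eps)\ll\eps^d,\qquad\|f^\eps\|_{2,\ell}\ll\eps^{d/2},\qquad\|f^\eps\|_\ell\ll1.
\]

\emph{Convergence.} If the ball is missed at a time $t\in[k,k+1]$, then $x_k(s)$ has covering radius $\gg e^{-r(k)}$. By transference, $\lambda_1(x_k(s)^*)\ll e^{r(k)}$. By \eqref{EE} this happens on a set of measure $\ll e^{dr(k)}+e^{-\delta k}$, and the Borel--Cantelli lemma applies.

\emph{Divergence.} We first claim that there are $\zeta_0,\zeta_1>0$ with the following property. For $t,Q,c$ as in Proposition \ref{avoid}, and for $s$ in at least half of $Q$, the grid $cg_t\Lambda_{\Phi(s),\vb}$ misses the ball of radius $\zeta_0$ and its lattice has $\lambda_1\ge\zeta_1$.

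The argument is in the spirit of \cite{BV}. By \eqref{poly} we may work with the grids $h(s)(\Z^d+(\vb,0))$. Choose $\zeta_1<1$ so that $\lambda_1(h(s)\Z^d)\ge\zeta_1$ on three quarters of $Q$. Let $S$ be the set of $s\in Q$ at which this inequality holds but $\|h(s)v\|<\zeta_0$ for some $v\in\Z^d+(\vb,0)$. Here $\zeta_0<\zeta_1/3$. Since $\vb\notin\Z^m$ we have $\|v\|\gg1$, and so $\sup_Q\|h(\cdot)v\|>1$ by \eqref{poly}. Hence there is a cube $Q_s\subset3Q$ centered at $s$ on which the supremum of $\|h(\cdot)v\|$ equals $\zeta_1/3$. At each point of $S\cap Q_s$ the short grid point must come from this same $v$. So $|S\cap Q_s|\ll(\zeta_0/\zeta_1)^\alpha|Q_s|$ by \eqref{remez}. The Besicovitch covering theorem gives $|S|\le|Q|/4$ for small $\zeta_0$, which proves the claim.

For a grid as in the claim, the lattice has a bounded basis with bounded dual basis. Some vector of the dual basis has $|\chi|\ge2c_0$, where $c_0=c_0(\zeta_0,\zeta_1)>0$. For a large constant $M$, the cube $[M,2M]^d$ contains two dual vectors which differ by this one. So it contains a dual vector with $|\chi|\ge c_0$.

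Put $\eta_k=c_1\min(1,e^{r(k)})$ with a small $c_1>0$, and keep only the large $k$ with $\eta_k\ge1/k$. Then still $\sum\eta_k^d=\infty$. Let $\cE_k$ be the set of $s$ for which $g_k\Lambda_{\Phi(s),\vb}$ has a dual vector with $\|v\|\le C_0\eta_k$ and $|\chi(v)|\ge c_0$. Here $C_0$ is a large constant depending on the bound for $c_Q$. If $c_1\le c_0/(dC_0)$, such a grid misses the ball of radius $e^{-r(k)}$. So it suffices to show that $\limsup\cE_k$ has full measure in $B$.

Let $L=(M/\eta_k)^d$, and apply the claim with $t=k$ and $c=(\eta_k/M)\diag(1,L,1,\dots,1)\,c_Q^{-1}$. For half of the $s\in Q$, the grid $c_Q^{-1}g_k\Lambda_{\Phi(s),\vb}$ has a dual vector $v$ with
\[
|\chi(v)|\ge c_0,\qquad v_2\in[L\eta_k,2L\eta_k],\qquad v_j\in[\eta_k,2\eta_k]\quad(j\ne2).
\]
On dual vectors $w(\theta)$ acts by $v_2\mapsto v_2-\theta v_1$. By \eqref{shift}, $s+\theta e^{-\omega k}e_1\in\cE_k$ whenever $|\theta-v_2/v_1|\le\frac12$. Averaging over $\theta\in[0,3L]$, we find that for every cube $B'\subset B$ and all large $k$,
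\[
|\cE_k\cap B'|\ge\eta_k^d\,|B'|/(7M^d).
\]

Next put $f_k=f^{C_0\eta_k}$, so that $f_k\circ x_k\ge\mathbf 1_{\cE_k}$. For $k\le j$, the mean of $f_k(x_k(s))f_j(x_j(s))$ over $B'$ is
\[
\mu(f_k)\mu(f_j)+\begin{cases}O\big(e^{-\delta(j-k)}+e^{-\delta k}\eta_j^d\big),&j-k>\sqrt k,\\[2pt]
O\big(e^{-\gamma_0(j-k)/m}(\eta_k\eta_j)^{d/2}+e^{-\delta k/2}\big),&j-k\le\sqrt k.\end{cases}
\]
The first case is \eqref{EE}. For the second, apply \eqref{EE} at the single time $k$ to $f_k\cdot(f_j\circ g_{j-k})$, and then use \eqref{mix}. The errors for $k,j\le N$ sum to $O(1+\sum_{k\le N}\eta_k^d)$. The Kochen--Stone lemma now gives $|B'\cap\limsup\cE_k|\gg|B'|$, with a constant independent of $B'$. The Lebesgue density theorem finishes the proof.
\end{proof}

\section{Completion of the proofs: an entropy argument}

It remains to prove Theorem \ref{unip}. The outline follows \cite{LMW,BH,BHZ}: one starts from non-concentration, passes to almost full dimension, and ends with the spectral gap. Those papers gain dimension through projection theorems. Here we gain it from the near independence of the past and the future of an $a$-orbit (Lemmas \ref{indep} and \ref{full}). This use of entropy is related to \cite{MT} and to saturation along subspaces in \cite{Ho}.

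\subsection{Set-up}
Suppose that the theorem is false. Then it fails for a sequence of data $(\delta,N,y,f)$ with $\delta\to0$ and $N\to\infty$. We work along this sequence, and all $o(\cdot)$ terms are uniform in the other variables. Write $A\lessapprox A'$ for $A\le2^{o(N)}A'$. Call $h\in G$ \emph{tame} if $\|h\|\lessapprox1$. Products and inverses of tame elements are tame, and $\Gamma$ has $2^{o(N)}$ tame elements. All times and scales in this section are integers.

We may assume that $\zeta=P_Nf(y)$ is positive, so that $\zeta>2^{-\delta N}$. For $\theta\in[0,1)$ put $\theta_t=4^{-t}\lfloor4^t\theta\rfloor$ and $y_t=a^tw(\theta_t)y$. Then $P_{N-t}f(y_t)$ is the conditional expectation of $f(a^Nw(\theta)y)$ given $\theta_t$. This is a martingale bounded by $1$. By optional stopping, it stays at least $\zeta/2$ on a set of measure at least $\zeta/2$. The exceptional set in the theorem has measure less than $\zeta/4$. So there is $\Omega\subset[0,1)$ with $|\Omega|\gtrapprox1$ such that
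\begin{equation}\label{omega}
P_{N-t}f(y_t)\gtrapprox1\quad\text{and}\quad a^tw(\theta)y\in X(\delta,N)\qquad(\theta\in\Omega,\ 0\le t\le N).
\end{equation}
From now on $\theta$ is uniformly distributed on $\Omega$.

We write $\HH$ and $\II$ for Shannon entropy and mutual information, in bits. If $Z$ is a vector, $[Z]_q$ denotes the dyadic cube of side $2^{-q}$ containing it. All our discrete variables take $2^{O(N)}$ values. We say that $Y$ \emph{determines} $Z$ if, outside an event of probability $o(1)$, each value of $Y$ is compatible with $2^{o(N)}$ values of $Z$. In that case $\HH(Z\mid Y)=o(N)$.

By reduction theory we can choose, measurably, a tame $h_t\in G$ with $h_t\Gamma=a^tw(\theta)y$. Put
\[
\vartheta_t=4^t(\theta-\theta_t),\qquad\hat h_t=w(-\vartheta_t)h_t,\qquad\cA_t=(\theta_t,\hat h_t).
\]
As $\hat h_t$ is a tame representative of $y_t$, the variable $\cA_t$ takes $\lessapprox4^t$ values. Given $\cA_t$, the variable $\vartheta_t$ is uniform on a subset of $[0,1]$. Since $|\Omega|\gtrapprox1$, this subset has measure $\gtrapprox1$ with probability $1-o(1)$. Hence
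\begin{equation}\label{fresh}
\HH([\vartheta_t]_q\mid\cA_t)\ge q-o(N)\qquad(q\le2N).
\end{equation}
It also follows that two copies of $\vartheta_t$ which are conditionally independent given $\cA_t$ are at distance $\gtrapprox1$ with probability $1-o(1)$.

With $\Pi=E_{11}+E_{22}$ and the Euclidean norm on matrices, define
\[
\gamma_{t,t'}=h_{t'}^{-1}a^{t'-t}h_t\in\Gamma,\qquad
\xi_t=\frac{h_t^{-1}E_{21}h_t}{\|h_t^{-1}E_{21}h_t\|},\qquad
\eta_t=\frac{h_t^{-1}E_{12}h_t}{\|h_t^{-1}E_{12}h_t\|},\qquad
\Pi_t=h_t^{-1}\Pi h_t.
\]
Then $\gamma_{t,t''}=\gamma_{t',t''}\gamma_{t,t'}$ and $\Pi_{t'}=\gamma_{t,t'}\Pi_t\gamma_{t,t'}^{-1}$. Both $\eta_t$ and $\Pi_t$ are functions of $\cA_t$. One can think of $\xi_t$ and $\eta_t$ as the forward and backward endpoints of the $a$-orbit.

\subsection{The backward endpoint avoids hyperplanes}
The passage from approximate to exact linear relations in the next proof is familiar from \cite{BG}.

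\begin{lem}\label{noncon}
There is $\kappa=\kappa(d)>0$ with the following property. Let $u\asymp N$ and $u\le t\le N$. Then for large $N$, every unit linear form $M$ on $\fg$ satisfies $\PP(|M(\eta_t)|\le2^{-u})\le2^{-\kappa u}$.
\end{lem}

\begin{proof}
Put $D=\dim W$, $b=5D(K+2)$ and $\kappa=b^{-D}/(7D)$. For $0\le i\le D$ put $L_i=\lfloor b^{-i}u/(3D)\rfloor$. Suppose that the bound fails. Since $|\Omega|\gtrapprox1$, there is an interval of length $2^{L_0}$ in which the numbers $4^t\theta$ with $\theta\in\Omega$ and $|M(\eta_t)|\le2^{-u}$ have density at least $2^{-2\kappa u}$. Translate one of these numbers to $0$, and call the translated set $\cR$. For $x\in\cR$ the corresponding $h_t$ has the form $w(x)h\gamma_x$, where $h$ is fixed and tame and $\gamma_x\in\Gamma$. In particular $\|\Ad\gamma_x\|\lessapprox4^{L_0}$.

Write $M(Y)=\tr(M'Y)$ with $M'\in\fg$. The linear form $S\mapsto\tr(S(M')h^{-1}E_{12}h)$ on $W$ has norm $\gtrapprox1$. Its values at the integer points $\Ad\gamma_x$ are $\lessapprox2^{-u}$. If these points spanned $W$, Cramer's rule would make its norm $\lessapprox4^{DL_0}2^{-u}\le2^{-u/3}$. So they span a proper subspace.

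Subdivide our interval dyadically. For $x\in\cR$, let $\cW_i(x)$ be the span of the $\Ad\gamma_{x'}$, where $x'\in\cR$ lies in the same subinterval of length $2^{L_i}$ as $x$. Then $W\ne\cW_0(x)\supset\dots\supset\cW_D(x)\ne0$, so two consecutive terms agree. By pigeonholing, there are $i<D$ and a subinterval $J$ of length $2^{L_i}$ in which
\[
\cR'=\{x\in\cR\cap J:\cW_i(x)=\cW_{i+1}(x)\}
\]
has density at least $2^{-2\kappa u}/D$. The space $\cW=\cW_i(x)$ is the same for all $x\in\cR\cap J$. Let $\mathbf w\in\bigwedge W$ be its primitive integral Pl\"ucker vector. It is not $G$-fixed. Otherwise $\cW$ would contain $\Ad G$, which spans $W$ by Burnside's theorem.

For $x\in\cR'$, the space $\cW$ has a basis of elements $\Ad\gamma_{x'}$ with $|x-x'|\le2^{L_{i+1}}$. Their wedge product is a nonzero integer multiple of $\mathbf w$. Each $w(x)h\gamma_{x'}$ is $w(x-x')$ times a tame element. Hence $\|w(x)h\mathbf w\|\lessapprox4^{DL_{i+1}}$ on $\cR'$.

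The map $x\mapsto w(x)h\mathbf w$ is a polynomial of degree at most $2D$, and $2\kappa u\le L_{i+1}$ for large $N$. By \eqref{remez}, its norm is at most $R=2^{5DL_{i+1}}$ on all of $J$. By Markov's inequality for polynomials, its derivative $E_{12}w(x)h\mathbf w$ has norm $\ll R2^{-L_i}\le R^{-K-1}$ on $J$. So $w(x)h\Gamma$ is $R$-resonant for $x\in\cR'$. As $\delta N\le5DL_{i+1}\le N$, this contradicts \eqref{omega}.
\end{proof}

\subsection{The forward endpoint has almost full entropy}
Fix a small $\eps>0$. Constants in terms such as $O(\sqrt\eps)$ depend only on $d$, and $N$ is large in terms of $\eps$.

\begin{lem}\label{indep}
There are a power of two $p\asymp_\eps N$ and a time $t\in[p,N/4]$ with $\II([\xi_t]_p;[\eta_t]_p)\le\eps p$.
\end{lem}

\begin{proof}
The quantity $\HH(\gamma_{t,t'})$ is subadditive over adjacent intervals, and is at most $d^2(t'-t)+o(N)$. Let $L$ be the power of two in $(N/8,N/4]$. Let $S_j$ be the sum of $\HH(\gamma_{t,t'})$ over the $2^j$ dyadic subintervals $[t,t']$ of $[0,L]$ of length $2^{-j}L$. For $J=\lceil4d^2/\eps\rceil$ we have $0\le S_0\le\dots\le S_J\le2d^2L$. So $S_{j+1}-S_j\le\eps L/2$ for some $j<J$. With $p=2^{-j-1}L$, one of the intervals $[t-p,t+p]$ of level $j$ satisfies
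\[
\II(\gamma_{t-p,t};\gamma_{t,t+p})\le\HH(\gamma_{t-p,t})+\HH(\gamma_{t,t+p})-\HH(\gamma_{t-p,t+p})\le\eps p.
\]
Up to errors $\lessapprox2^{-p}$, the matrices $2^{-p}\gamma_{t,t+p}$ and $2^{-p}\gamma_{t,t+p}^{-1}$ equal $h_{t+p}^{-1}E_{11}h_t$ and $h_t^{-1}E_{22}h_{t+p}$. So they give the lines through $e_1^\top h_t$ and $h_t^{-1}e_2$ to that precision. Thus $\gamma_{t,t+p}$ determines $[\xi_t]_p$. In the same way $\gamma_{t-p,t}$ gives the lines through $h_t^{-1}e_1$ and $e_2^\top h_t$, and determines $[\eta_t]_p$. Starting with $\eps/2$ in place of $\eps$ absorbs the error $o(N)$.
\end{proof}

\begin{lem}\label{full}
For these $t$ and $p$ one has $\HH([\xi_t]_p)\ge(2d-3-O(\eps^{1/3}))\,p$.
\end{lem}

\begin{proof}
We drop the subscript $t$. The point $\xi$ lies in the set $\mathcal F\subset\fg$ of nilpotent matrices of rank one and norm one. This is a compact manifold of dimension $\nu=2d-3$. The group $G$ acts on it by normalized conjugation, with open orbits. For $Y\in\fg$ let $Y^*$ be the corresponding vector field. Then $Y\mapsto Y^*(x)$ maps $\fg$ onto $T_x\mathcal F$ for every $x\in\mathcal F$.

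Where convenient, we identify a cube with a fixed point of $\fg$ in it. Let $\eta^1,\dots,\eta^\nu$ be conditionally independent given $[\xi]_p$, with each pair $([\xi]_p,\eta^i)$ distributed as $([\xi]_p,[\eta]_p)$. Conditional independence gives
\begin{equation}\label{info}
\II\big([\xi]_p;\eta^1,\dots,\eta^\nu\big)\le\nu\eps p,\qquad\II\big(\eta^i;[\xi]_p,\eta^1,\dots,\eta^{i-1}\big)\le\eps p.
\end{equation}
Fix a power of two $q\in[\eps p,p/2]$, and put $\cD=([\xi]_q,\eta^1,\dots,\eta^\nu)$. Let $\xi^0$ be a point of $\mathcal F\cap[\xi]_q$ depending only on this cube, and put $v_i=(\eta^i)^*(\xi^0)$. Let $Z_0=[\xi]_{2q}$. Let $Y_i$ and $Z_i$ be the cubes of side $2^{-2q}$ containing the orthogonal projections of $Z_0$ to $v_i^\perp$ and to $\{v_1,\dots,v_i\}^\perp$ respectively.

\emph{Step 1: each direction $v_i$ carries full entropy.} We claim that
\begin{equation}\label{sat}
\HH(Z_0\mid\cD,Y_i)\ge q-O(\eps p).
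\end{equation}
First condition only on $([\xi]_q,\eta^i,Y_i)$. For this we may take $\eta^i=[\eta]_p$. Given $\cA$, the point $\xi$ moves with $\vartheta$ along an integral curve of $-(\hat h^{-1}E_{12}\hat h)^*$. This field is a multiple of $\eta^*$ by a factor of size $\lessapprox1$. So while $\vartheta$ stays in an interval of length $2^{-q}$, the cube $[\xi]_q$ takes $2^{o(N)}$ values. For each of these values, $\xi$ stays within distance $\lessapprox2^{-2q}$ of a translate of $\R v_i$. Thus $(\cA,[\vartheta]_q)$ determines $([\xi]_q,\eta^i,Y_i)$.

On the other hand, $\xi$ gives the line through $(e_1+\vartheta e_2)^\top\hat h$. So $(\cA,Z_0)$ determines $[\vartheta]_{2q}$. By \eqref{fresh},
\[
\HH(Z_0\mid[\xi]_q,\eta^i,Y_i)\ge\HH([\vartheta]_{2q}\mid\cA,[\vartheta]_q)-o(N)\ge q-o(N).
\]
The variables $Z_0$, $[\xi]_q$ and $Y_i$ are functions of $([\xi]_p,\eta^i)$. So by the chain rule and \eqref{info}, conditioning also on the other $\eta^j$ costs at most $\nu\eps p$. This proves \eqref{sat}.

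\emph{Step 2: the directions are transversal.} Given $[\xi]_p,\eta^1,\dots,\eta^{i-1}$, choose a unit vector of $T_{\xi^0}\mathcal F$ orthogonal to $v_1,\dots,v_{i-1}$. Its inner product with $Y^*(\xi^0)$ is a linear form in $Y$ of norm $\gg1$. Let $M$ be the normalization of this form. Put $u=\lfloor\sqrt\eps\,p\rfloor$, and let $\mathcal B$ be the event $|M(\eta^i)|\le2^{-u-1}$.

If $\eta^i$ were independent of the data defining $M$, then $\mathcal B$ would have probability at most $2^{-\kappa u}$ by Lemma \ref{noncon}. The data processing inequality for relative entropy and \eqref{info} therefore give
\[
\PP(\mathcal B)\le\frac{\eps p+1}{\kappa u}=O(\sqrt\eps).
\]
Outside $\mathcal B$, the vector $v_i$ is at distance $\gg2^{-u}$ from the span of $v_1,\dots,v_{i-1}$. In that case $(\cD,Y_i,Z_{i-1})$ leaves only $2^{O(u)}$ possibilities for $Z_0$. Hence $\HH(Z_0\mid\cD,Y_i,Z_{i-1})=O(\sqrt\eps\,p)$.

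Given $\cD$, each of $Y_i$ and $Z_{i-1}$ leaves $O(1)$ possibilities for $Z_i$. Together with \eqref{sat}, this yields
\[
\HH(Z_{i-1}\mid\cD)-\HH(Z_i\mid\cD)\ge\HH(Z_{i-1}\mid\cD,Y_i)-O(1)\ge q-O(\sqrt\eps\,p).
\]
Summing over $i$ gives $\HH([\xi]_{2q}\mid[\xi]_q)\ge\nu q-O(\sqrt\eps\,p)$. Summing over the $O(\log(1/\eps))$ values of $q$ proves the lemma.
\end{proof}

\subsection{Carrying the entropy forward}
Lemma \ref{full} holds at a time which we cannot choose. To reach times near $N$ we use the quantity
\[
\Theta(t,q)=\HH([\Pi_t]_q).
\]
It measures entropy transversal to the centralizer $S$ of $\Pi$, which has codimension $4d-8$ in $G$. Blocks of matrices will refer to the splitting $d=2+(d-2)$. In the next three lemmas $t$ is arbitrary.

\begin{lem}\label{back}
If $\tau\asymp N$ and $t+\tau\le N$, then $\HH\big(\gamma_{t,t+\tau},[\xi_t]_{2\tau}\mid[\Pi_{t+\tau}]_\tau\big)\le2\tau+o(N)$.
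\end{lem}

\begin{proof}
Fix a value of $[\Pi_{t+\tau}]_\tau$ and one compatible value $h^*$ of $h_{t+\tau}$. For every compatible value $h$, the matrix $c=h(h^*)^{-1}$ is tame and has off-diagonal blocks $\lessapprox2^{-\tau}$. So its upper left block $\bar c$ satisfies $|\det\bar c|\gtrapprox1$. Record the direction of the second row of $\bar c$ to within $4^{-\tau}$. This costs $2\tau+O(1)$ bits. We show that the record determines $\gamma=\gamma_{t,t+\tau}$ and $[\xi_t]_{2\tau}$.

Take two samples with the same record, and mark the second with tildes. The matrix $z=\tilde hh^{-1}$ is tame and has off-diagonal blocks $\lessapprox2^{-\tau}$. Since $zc=\tilde c$, the upper left block of $z$ is $\bar{\tilde c}\,\bar c^{-1}$ up to an error $\lessapprox4^{-\tau}$. Hence $|z_{21}|\lessapprox4^{-\tau}$. It follows that $z'=a^{-\tau}za^\tau$ is tame. Moreover, the off-diagonal entries in its first row and in its second column are $\lessapprox4^{-\tau}$.

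Now $\tilde h_t=z'h_t\gamma^{-1}\tilde\gamma$, so $\gamma^{-1}\tilde\gamma$ is tame. If $\gamma=\tilde\gamma$, the lines through $e_1^\top h_t$ and $h_t^{-1}e_2$ agree with those of the second sample to within $\lessapprox4^{-\tau}$. The same then holds for $\pm\xi_t$.
\end{proof}

The next inequality is an entropy analogue of the subcritical estimates of \cite{BH}.

\begin{lem}\label{heat}
If $\tau\asymp N$, $t+\tau\le N$ and $5\tau\le q\le N$, then
\[
\Theta(t+\tau,q)\ge\tfrac12\Theta(t,q-\tau)+\tfrac12\Theta(t,q+\tau)-o(N).
\]
\end{lem}

\begin{proof}
Let $\gamma=\gamma_{t,t+\tau}$ and $Z=(\gamma,[\Pi_{t+\tau}]_q)$. By Lemma \ref{back},
\[
\HH(Z)\le\Theta(t+\tau,q)+2\tau+o(N).
\]
For two samples with the same $Z$, put $Y=\hat h_t(\tilde\Pi_t-\Pi_t)\hat h_t^{-1}$. Then $\|\Ad(a^\tau w(\vartheta_t))Y\|\lessapprox2^{-q}$, so $\|Y\|\lessapprox2^{2\tau-q}$. As $\Pi+Y$ is idempotent, the diagonal blocks of $Y$ are $O(\|Y\|^2)$, hence $\lessapprox2^{-q-\tau}$. The off-diagonal blocks consist of the vectors $x=(Y_{1j},Y_{2j})$ and $x=(Y_{j2},-Y_{j1})$ with $j\ge3$. Each of these satisfies
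\begin{equation}\label{strip}
|x_1+\vartheta_tx_2|\lessapprox2^{-q-\tau},\qquad|x_2|\lessapprox2^{\tau-q}.
\end{equation}
So $Z$ determines $[\Pi_t]_{q-\tau}$.

Let $(Z',\gamma',\vartheta'_t)$ be a conditionally independent copy of $(Z,\gamma,\vartheta_t)$ given $\cA_t$. It has the same $\hat h_t$ and $\Pi_t$. Each of $Z$ and $Z'$ determines $[\Pi_t]_{q-\tau}$, so
\[
2\HH(Z)\ge\HH(Z,Z')+\Theta(t,q-\tau)-o(N).
\]
For two samples with the same $(Z,Z')$, the first bound in \eqref{strip} holds with both $\vartheta_t$ and $\vartheta_t'$. Since $|\vartheta_t-\vartheta_t'|\gtrapprox1$ with probability $1-o(1)$, the pair $(Z,Z')$ determines $[\Pi_t]_{q+\tau}$. This variable is a function of $\cA_t$, so
\[
\HH(Z,Z')\ge\Theta(t,q+\tau)+2\HH(\gamma\mid\cA_t)-o(N).
\]
Finally, for two samples with the same $(\cA_t,\gamma)$, the element $\tilde h_{t+\tau}h_{t+\tau}^{-1}=w(4^\tau(\tilde\vartheta_t-\vartheta_t))$ is tame. So $(\cA_t,\gamma)$ determines $[\vartheta_t]_{2\tau}$, and $\HH(\gamma\mid\cA_t)\ge2\tau-o(N)$ by \eqref{fresh}. Combining the four entropy inequalities proves the lemma.
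\end{proof}

The spectral gap enters through a version of an argument of Venkatesh \cite{V}.

\begin{lem}\label{gap}
There is $c=c(d)>0$ such that if $\tau\asymp N$, $\tau\le N$ and $q=2\tau+O(1)$, then
\[
\Theta(N-\tau,q)\le(4d-8-c)\,q+o(N).
\]
\end{lem}

\begin{proof}
By \eqref{mix},
\[
\|P_\tau f\|_{L^2}^2=\int_0^1\!\!\int_0^1\mu\big(f\cdot(f\circ w(4^\tau(x-x')))\big)\,dx\,dx'\ll2^{-cq}.
\]
Let $s\in S$ be $\eps'$-close to the identity. For $x\in[0,1]$ we can write $w(x)s=s'w(x')$, where $x'=(s_{12}+xs_{22})/(s_{11}+xs_{21})$, $s'\in S$ and $s'_{12}=0$. Here $a^\tau s'a^{-\tau}=I+O(\eps')$, and $x\mapsto x'$ is $O(\eps')$-close to the identity in $C^1$. So translation by $s$ changes $P_\tau f$ by $O(\eps')$. The same holds for translation by an element of $G$ within $\eps'2^{-q}$ of the identity, because $\|\Ad a^\tau\|\ll2^q$.

Let $\mathcal U$ be the product of the $\eps'2^{-q}$-ball of $G$ and the $\eps'$-ball of $S$, in this order. Take $\eps'=2^{-o(N)}$ sufficiently small, and put $t=N-\tau$. The set $\mathcal U$ has Haar measure $\gtrapprox2^{-(4d-8)q}$. By \eqref{omega}, $P_\tau f\gtrapprox1$ on $\mathcal U\hat h_t\Gamma$. For $h\in\mathcal U\hat h_t$, the matrix $h^{-1}\Pi h$ is within $2^{-q}$ of $\Pi_t$.

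Suppose that $[\Pi_t]_q$ takes $\mathcal N$ values, and choose one $\hat h_t$ for each. The sets $\mathcal U\hat h_t$ have bounded overlap. Their union consists of tame elements, so it projects to $X$ with multiplicity $2^{o(N)}$. Therefore $\mathcal N2^{-(4d-8)q}\lessapprox2^{-cq}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{unip}]
Take $t$ and $p$ from Lemma \ref{indep}, and put $q=p/2$ and $t_1=t+q$. Lemma \ref{full}, together with Lemma \ref{back} for $\tau=q$, gives
\[
\Theta(t_1,q)\ge\HH([\xi_t]_p)-p-o(N)\ge(4d-8-O(\eps^{1/3}))\,q.
\]
Fix a large integer $J$ depending on $\eps$, and put $\tau=\lfloor(N-q/2-t_1)/J\rfloor$. Let $q_0=q,q_1,\dots,q_J$ be a simple random walk with steps $\pm\tau$. By Kolmogorov's inequality, it leaves $[(1-\eps)q,(1+\eps)q]$ with probability at most $N^2/(J\eps^2q^2)$. Since $q\asymp_\eps N$, we can choose $J$ so that this probability is at most $\eps$ and $5\tau\le q/2$.

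Apply Lemma \ref{heat} $J$ times, using $\Theta\ge0$ on the paths which leave the interval. Since $|\Theta(t_1,q')-\Theta(t_1,q)|\le d^2|q'-q|$, we obtain
\[
\Theta(t_1+J\tau,q)\ge(1-\eps)\Theta(t_1,q)-d^2\eps q-o(N)\ge(4d-8-O(\eps^{1/3}))\,q.
\]
But $N-(t_1+J\tau)=q/2+O(J)$, so Lemma \ref{gap} bounds the left side by $(4d-8-c)q+o(N)$. For small $\eps$ and large $N$ this is a contradiction.
\end{proof}

This completes the proofs of Theorems \ref{equi}, \ref{main} and \ref{inhom}.

\section{Concluding remarks and open questions}

\subsection{Self-similar measures}
Let $\sigma$ be a self-similar measure on $\R^m=M_{m,1}$, defined by finitely many contracting similarities and not supported on an affine hyperplane. B\'enard, He and Zhang \cite[Theorem 1.2]{BHZ} proved the single-time case of \eqref{EE} for $\sigma$. For each $\eta>0$, the estimate \eqref{EE} is also known in the range $t_2\ge(1+\eta)t_1$; see \cite[\S8]{BHZ} and \cite[\S2]{Sha}. In the remaining range, with $\eta$ small, apply the single-time estimate to $f_1\cdot(f_2\circ g_{t_2-t_1})$ and then use \eqref{mix}. So $\sigma$ has property \eqref{EE}, and Proposition \ref{law} applies. For instance, the series \eqref{series} also governs the $\psi$-Dirichlet points of the middle-thirds Cantor set.

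\subsection{Smoothness and weights}
The proof of Proposition \ref{avoid} uses Taylor polynomials of high degree. It does not cover maps which have only as many derivatives as the definition of nondegeneracy requires. We have also not treated the weighted problem of \cite{KSY,SY}, which on manifolds would need a weighted form of Lemma \ref{expand}.

\subsection{Other manifolds}
Admissibility was used in two ways: it gives a tangent direction of rank one, and it gives the expansion in Lemma \ref{expand}. General submanifolds of $M_{m,n}$ need not have the first property, and proper affine subspaces of $\R^n$ do not have the second. It would be interesting to determine exactly which of these obey the law of Theorem \ref{main}.

\end{document}
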